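\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{stmt}[1]{\vskip .1in\noindent{\bf #1.} \sl}{\par\vskip .1in}
\title{Closed Minimal Surfaces Are Dense among All Minimal Surfaces in a Compact Riemannian Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least three with an arbitrary smooth Riemannian metric. We prove that every open minimal surface in $M$ (two-sided if $\dim M=3$) is a smooth limit, on compact sets, of closed immersed minimal surfaces. In particular, for every metric and in every codimension there are infinitely many closed minimal surfaces free of branch points, and their tangent planes are dense.
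\end{abstract}

\section{Introduction}

The aim of this article is to determine how plentiful closed minimal surfaces are in a closed Riemannian manifold $M$. The model for such questions is the theory of closed geodesics. There one first asks for a single closed geodesic, then for infinitely many, and finally whether every geodesic segment is a limit of pieces of closed geodesics. The last property holds in negative curvature, but it fails for some metrics \cite{We}.

For surfaces, the first question goes back to Sacks and Uhlenbeck \cite{SU}, who found a branched minimal sphere whenever $M$ is not aspherical. With a view to a Morse theory that would answer the second, Moore \cite{Mo} proved that for a generic metric in dimension at least four, prime closed minimal surfaces are nondegenerate immersions with transversal crossings. Among the obstacles to such a theory are bubbling, degeneration of conformal structure, and the branched covers of surfaces already found.

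In dimension three the second question is a conjecture of Yau, proved by Song \cite{So} after work of Marques and Neves \cite{MN}. For generic metrics in this dimension, the closed minimal surfaces have dense union \cite{IMN} and dense tangent planes \cite{DT}. In higher codimension, Cheng and Zhou \cite{CZ} recently found one closed branched minimal surface in every closed manifold of dimension four or five. Nguyen \cite{Ng} found two in every dimension, and a dense collection when the metric is generic.

We will show that for surfaces even the third question has a positive answer, with no assumption on the metric. Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge3$.

\vskip .1in\noindent
{\bf Definition.} A minimal immersion $f:\Sigma\to M$ is a {\em limit of closed minimal surfaces\/} if for each relatively compact open set $\Omega\subset\Sigma$ there are closed connected surfaces $\Sigma_i$, minimal immersions $f_i:\Sigma_i\to M$ and embeddings $\iota_i:\Omega\to\Sigma_i$ such that $f_i\circ\iota_i\to f$ in $C^\infty(\Omega)$.

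\begin{stmt}{Main Theorem}
Let $f:\Sigma\to M$ be a minimal immersion of a surface with no compact components. If $n=3$, assume that $f$ is two-sided. Then $f$ is a limit of closed minimal surfaces, which can be taken orientable if $\Sigma$ is orientable.
\end{stmt}

\begin{stmt}{Corollary 1}
For every metric on $M$, the tangent planes of closed orientable immersed minimal surfaces are dense in the bundle of two-planes of $M$. In particular, there are infinitely many such surfaces with distinct images.
\end{stmt}

\begin{stmt}{Corollary 2}
If $n\ge5$ and the metric is generic in the sense of \cite{Mo}, every embedded minimal surface with no compact components is a limit of closed embedded minimal surfaces.
\end{stmt}

Corollary 1 establishes Yau's conjecture for immersed surfaces in every codimension and for all metrics. The Main Theorem can be compared with the Runge theorems of L\'opez \cite{Lo} and Alarc\'on and L\'opez \cite{AL}, in which minimal surfaces in Euclidean space are approximated by complete ones of finite total curvature. We obtain no bound on the genus, and we make no claim of embeddedness for nongeneric metrics.

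The proof uses gluing rather than minimax. We take a very large number of small spheres, none of them minimal, whose first variations cancel on average. We add one closed surface containing the piece of $\Sigma$ to be approximated. These surfaces are then tied together, at random and away from that piece, by many tiny minimal surfaces with catenoidal ends. Each tie acts like a spring. The springs force the spheres to move together, so that on a large scale the system is governed by an elliptic operator on vector fields on $M$. An equilibrium of the system is a closed minimal surface.

Several ingredients have precedents. Assembling a closed surface from an equidistributed family of pieces is the strategy of Kahn and Markovi\'c \cite{KM}. The treatment of many small necks by logarithmic singularities comes from the doubling constructions of Kapouleas (see \cite{Ka}, \cite{CS}), and the use of $m$-noids as connecting pieces from Mazzeo and Pacard \cite{MP}. That many small constraints act like a potential is familiar from \cite{CM}.

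Here is the plan of the article. In \S\ref{S:family} we construct the family of spheres, and in \S\ref{S:junction} we study a single tie. The random arrangement is described in \S\ref{S:random}. The core of the argument is the linear estimate of \S\ref{S:linear}. The Main Theorem and its corollaries follow in \S\ref{S:proof} from Schauder's fixed point theorem.

\section{A stationary family of spheres}\label{S:family}

For a compact immersed surface $S$ and a vector field $X$ on $M$, we write $\delta S(X)=\int_S\hbox{div}_SX$, and let $X^\perp$ denote the normal component of $X$ along $S$. We let $G$ be the bundle of oriented two-planes of $M$.

\begin{stmt}{Lemma 2.1}
There are an oriented ellipsoid $E\subset\R^3$, a compact manifold with boundary $\Theta$ with a smooth probability measure $d\theta$, a smooth family of embeddings $f_\theta:E\to M$ with images $S_\theta$, and constants $r,c>0$, with the following properties.
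\begin{enumerate}
\item $\int\delta S_\theta(X)\,d\theta=0$ for every $X$.
\item The second derivative of the mean area along the flow of $X$ is $\int_M\la\cL X,X\ra$, where $\cL$ is a self-adjoint elliptic operator of second order whose kernel consists of the Killing fields.
\item For each $y\in E$, the tangent plane of $f_\theta$ at $y$ has a smooth positive density on $G$.
\item If $0<\sigma=|y-y'|\le c$, the pair $(f_\theta(y),f_\theta(y'))$ has density at most $\sigma^{-n}/c$. At points $(x,x')$ with $4/3\le d(x,x')/(r\sigma)\le5/3$ the density is at least $c\sigma^{-n}$, and the conditional mean of $|\xi^\perp|^2$ is at least $c|\xi|^2$ for all $\xi\in T_xM$ orthogonal to the segment from $x$ to $x'$.
\end{enumerate}
\end{stmt}

\noindent Proof: Let $\Theta$ consist of the triples $\theta=(x,b,t)$, where $b:\R^n\to T_xM$ is an isometry and $1\le t\le2$. Give it the measure $w(x,b)\,dx\,db\,dt$ with $w$ smooth and positive. Regarding $E$ as a subset of $\R^n$, we start with
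$$f^r_\theta(y)=\exp_x(rt\,by).$$
For fixed $(y,t)$, the tangent plane of $f^r_\theta$ at $y$ defines a submersion from the frame bundle onto $G$ which is smooth in $r$ down to $r=0$. Hence for any diffeomorphism $\varphi$,
$$A_r(\varphi)=r^{-2}\int\hbox{Area}(\varphi\circ f^r_\theta)\,w=\int_G|\Lambda^2d\varphi(P)|\,v_r(P)\,dP,$$
where $v_r>0$ is smooth, also in $r\ge0$. The second variation of $A_0$ at the identity has symbol $\int|\xi^\top|^2|\eta^\perp|^2v_0\,dP$, so it is elliptic.

Call $w$ {\em balanced\/} if $\int_{G_x}(\hbox{tr}_PS)\,v_0\,dP=\hbox{tr}\,S$ for all $x$ and all symmetric $S$. A suitable constant is balanced. If $w$ is balanced, the identity is critical for $A_0$. Expand the area and volume elements along the flow of $X$ and use the constancy of total volume. One finds that half the second variation is
\begin{equation}\label{E:Q}
\int_M\Bigl(|S|^2-\tfrac12(\hbox{tr}\,S)^2\Bigr)-\int_G|S^0_P|^2v_0\,dP .
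\end{equation}
Here $S$ is the symmetric part of $\nabla X$, and $S^0_P$ is the trace-free part of its restriction to $P$.

If $S$ is not scalar, $P\mapsto|S_P^0|^2$ is not of the form $\hbox{tr}_PS'$. Indeed, take orthonormal eigenvectors $e_1,e_2,e_3$, the first two having distinct eigenvalues. On the planes spanned by $e_1\cos t+e_2\sin t$ and $e_3$, the first function contains $\cos4t$ and the second does not. By compactness, we can choose $E$ so close to a flat disk that for nonscalar $S$, the function $q_S(b)=\int_{bE}|S^0_P|^2$ is never among the functions $\int_{bE}\hbox{tr}_PS'$. In these integrals $P$ is the tangent plane.

Now choose a balanced $w$ for which the kernel of (\ref{E:Q}) has least dimension, and let $X$ lie in the kernel. Let $\psi(x,\cdot)$ be the component of $q_{S(x)}$ orthogonal to the functions $\int_{bE}\hbox{tr}_PS'$. Then $w+\epsilon\psi$ is balanced, and the value of (\ref{E:Q}) at $X$ changes by a nonzero multiple of $\epsilon\int\psi^2$. If $\psi\ne0$, the kernel becomes smaller for small $\epsilon\ne0$. So $\psi=0$, and $S$ is everywhere scalar. Since $n\ge3$, the vanishing of (\ref{E:Q}) now gives $S=0$. Thus the kernel consists of the Killing fields.

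For small $r$, the implicit function theorem in $C^{3,\alpha}$ gives a diffeomorphism $\varphi$ near the identity at which the gradient of $A_r$ is $Z\circ\varphi$, with $Z$ a Killing field. Since $A_r$ is invariant under the flow of $Z$, we have $Z=0$, and $\varphi$ is smooth by elliptic regularity. Set $f_\theta=\varphi\circ f^r_\theta$ and normalize the measure. Then 1 and 3 hold, and 2 follows from upper semicontinuity of the dimension of the kernel.

For 4, consider the map $\theta\mapsto(r\sigma)^{-1}\exp^{-1}_{f_\theta(y)}f_\theta(y')\in TM$. For small $r$ and $\sigma$ it is $C^1$-close to $(x,b,t)\mapsto t\,be$, where $e$ is a unit tangent vector to $E$ at $y$. This is a submersion onto the vectors of length between one and two, and along each fiber the tangent plane runs through all planes containing the given vector. The bounds in 4 follow, and Lemma 2.1 is proven.

\vskip .1in
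Define a positive definite tensor $W$ and an operator $\cL_0$ on $M$ by requiring that for all vector fields $U$,
$$\int\!\!\int_{S_\theta}\la X^\perp,U\ra\,d\theta=\int_M\la WX,U\ra,\qquad
\int\!\!\int_{S_\theta}\la(\nabla^*\nabla+1)X^\perp,U\ra\,d\theta=\int_M\la\cL_0X,U\ra ,$$
where $\nabla$ is the normal connection. Both have smooth coefficients, by integration over the fibers of the submersions above. If $S^u$ is the graph of a normal field $u$ under the exponential map, the part of $\delta S^u(X)$ linear in $u$ has the form $\int_S\la u,\Lambda X\ra$, where $\Lambda X$ equals $\nabla^*\nabla X^\perp$ plus terms of lower order.

We call a family $Z_\theta$ of normal fields {\em null\/} if $\int\!\int_{S_\theta}\la Z_\theta,U\ra\,d\theta=0$ for all $U$. Tangential variations do not move a closed surface, so parts 1 and 2 of the lemma show that the first of the families
\begin{equation}\label{E:null}
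\Lambda X-(W^{-1}\cL X)^\perp,\qquad(\nabla^*\nabla+1)X^\perp-(W^{-1}\cL_0X)^\perp
\end{equation}
is null. The second is null by definition. In particular, $\cL-\cL_0$ has order at most one. We let $\Pi$ be the $L^2$-projection onto the Killing fields, so that $\cL+\Pi$ is invertible.

\section{Junctions}\label{S:junction}

\subsection{Euclidean models}

Let $m=4$ if $n=3$, $m=3$ if $n=4$, and $m=2$ if $n\ge5$. For a configuration $P=(P_1,\dots,P_m)$ of oriented two-planes in $\R^n$, put
$$\Gamma_P=\Bigl\{c\in P_1^\perp\oplus\dots\oplus P_m^\perp:\sum c_j=0\Bigr\}.$$
Its orthogonal complement consists of the $m$-tuples of normal components of a single vector. Let $e_j=(E_1-iE_2)/2$, where $E_1,E_2$ is an oriented orthonormal basis of $P_j$. For $c\in\Gamma_P$, distinct $p_j\in{\mathbb C}$ and nonzero $\lambda_j\in{\mathbb C}$, consider the harmonic map
\begin{equation}\label{E:model}
F(\zeta)=\sum_j\Bigl(2\,\hbox{Re}\,\frac{\lambda_je_j}{\zeta-p_j}-c_j\log|\zeta-p_j|\Bigr)
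\end{equation}
of the Riemann sphere punctured at the $p_j$. Its Hopf differential $F_\zeta\cdot F_\zeta\,d\zeta^2$ has at most double poles, so conformality amounts to $2m-3$ complex equations for $(p_j,\lambda_j)$. We call a solution {\em regular\/} if the only solutions of the linearized equations come from M\"obius transformations. The linearization is then surjective.

\begin{stmt}{Lemma 3.1}
There is a nonempty open set ${\mathcal O}$ of configurations with $\bigcap P_j=0$, and for $P\in{\mathcal O}$ and $0\ne c\in\Gamma_P$ a conformal immersion $F_{P,c}$ of the form (\ref{E:model}), smooth in $(P,c)$ and positively homogeneous of degree one in $c$, whose bounded Jacobi fields all come from translations. If $n=3$, any three of the $P_j$ meet only at $0$. If $n\ge4$, the same holds for any two.
\end{stmt}

\noindent Proof: We first show that an immersed solution is regular exactly when its bounded Jacobi fields come from translations.

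Let $v$ be a bounded normal Jacobi field. The variation $V=v+2\hbox{Re}(\xi F_\zeta)$ preserves conformality to first order when $\xi_{\bar\zeta}=v\cdot F_{\bar\zeta\bar\zeta}/|F_\zeta|^2$. The right side is $O(|\zeta-p_j|^2)$. This equation can be solved for a vector field $\xi$ on the sphere, and near $p_j$ the solution is complex affine up to $O(|\zeta-p_j|^2)$. Then $V$ is harmonic. It differs from a variation of $(p_j,\lambda_j)$ in (\ref{E:model}) by a bounded harmonic map, that is, by a constant. If $F$ is regular, $v$ is therefore the normal part of a constant.

Conversely, a solution $V$ of the linearized equations has bounded normal part. If this is the normal part of a constant $b$, then $V-b=2\hbox{Re}(\xi F_\zeta)$ with $\xi$ holomorphic and bounded near the punctures. So $\xi$ is a M\"obius field.

If $n\ge5$, take $P_1\cap P_2=0$ and $e_1\cdot e_2\ne0$, with $p_1=0$ and $p_2=1$. The single equation is
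$$|c_1|^2+8\lambda_1\lambda_2\,e_1\cdot e_2=0,$$
and we solve it with $\lambda_1=|c|$. The solution is regular. It is immersed because $c_1\cdot F$ has no critical points. These are the catenoids of Hoffman and Osserman \cite{HO}.

If $n=4$, take three distinct complex lines in ${\mathbb C}^2$, so that $e_j\cdot e_k=0$, and fix the $p_j$. The equations are
$$|c_j|^2+4\lambda_j(e_j\cdot c_k)\Bigl(\frac1{p_j-p_k}-\frac1{p_j-p_l}\Bigr)=0,\qquad\{j,k,l\}=\{1,2,3\}.$$
For $c\ne0$ each $c_k$ is nonzero, and $e_j\cdot c_k\ne0$ for $j\ne k$. So there is a unique solution, and it is regular. The $(0,1)$-component of $F_\zeta\,d\zeta$ has no zeros, since $c_1$ and $c_2$ are independent over ${\mathbb C}$. The implicit function theorem extends these immersed solutions to nearby configurations, uniformly for $|c|=1$.

If $n=3$, start with the four-ended surface of Jorge and Meeks \cite{JM}, which has the form (\ref{E:model}) and Gauss map $\zeta^3$. Its bounded Jacobi fields are the eigenfunctions with eigenvalue two for the metric pulled back by $\zeta^3$. Separation of variables gives the eigenvalues $\nu(\nu+1)$, where $\nu=|k|/3+j$ with $k\in{\mathbb Z}$ and $j\ge0$. So this eigenspace has dimension three, and the solution is regular. Perturb the $c_j$, keeping their sum zero, until any three are independent, and put $P_j=c_j^\perp$. For these and nearby planes $\Gamma_P$ is a line, and real multiples of one solution account for all $c\ne0$. This proves the lemma.

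\vskip .1in
Fix a closed ball in ${\mathcal O}$. A configuration is {\em admissible\/} if it is congruent under $O(n)$ to one in this ball. The orthogonal projection to $\Gamma_P$ is denoted by $\pi_P$. A solution of the following linear constraints turns out to be an ambient translation.

\begin{stmt}{Lemma 3.2}
Let $v(Q)\in Q^\perp$ be an $L^2$ section over the oriented Grassmannian of $\R^n$, such that $\pi_P(v(P_1),\dots,v(P_m))=0$ for almost every admissible $P$. Then $v(Q)$ is the normal component of a constant vector.
\end{stmt}

\noindent Proof: Integrate $|\pi_P(v(P_1),\dots,v(P_m))|^2$ against a nonzero continuous invariant function $\chi\ge0$ supported in the admissible set. The diagonal terms define a multiplication operator. It is positive definite, because $O(n-2)$ is transitive on unit normals. The other terms define an integral operator with continuous kernel. So the solutions form a finite-dimensional $SO(n)$-invariant space, and are therefore real analytic.

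If $n=3$ or $4$, fix $P_2,\dots,P_m$ and subtract a constant vector so that $v$ vanishes on them. Then $v(P_1)=0$ for an open set of $P_1$, and hence $v=0$.

If $n\ge5$, analyticity gives $v(Q)-v(Q')\in Q+Q'$ whenever $Q\cap Q'=0$. Subtract a constant so that $v$ vanishes at two generic planes $Q_1$ and $Q_2$. Then $v(Q)\in(Q+Q_1)\cap(Q+Q_2)$ for generic $Q$, which forces $v=0$ if $n\ge6$. If $n=5$, the value at a third generic plane is confined to a line, and it determines $v$ in the same way. An invariant complement to the constant vectors thus has dimension at most one. It consists of invariant sections, and these vanish. This proves the lemma.

\subsection{Inserting a junction}

Let $\ell>0$ be small. Suppose that $m$ oriented surfaces from a fixed compact family carry marked points within $C\ell^2$ of a point $o\in M$. Suppose also that their tangent planes at these points, transported to $o$, form an admissible configuration $P$. In this subsection we divide all lengths by $\ell$. About each surface we use Fermi coordinates, with normal coordinates $z$ on the surface and a radially parallel normal frame. The metric is then within $O(\ell)$ of the Euclidean one. Fix $0<\alpha<1$.

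Let $h_j$ be normal fields on the circles $|z|=1$, with means $\bar h_j$, such that $\|h_j\|_{2,\alpha}\le\epsilon$. Here $\ell\le\epsilon\le\epsilon_0$, and $\epsilon_0$ is a small constant. Each $h_j$ bounds a unique small minimal disk $D_j$, the graph of a function $d_j$.

\begin{stmt}{Lemma 3.3}
There are an immersed oriented minimal surface ${\mathcal J}$ with the same oriented boundary as $\bigcup D_j$, and vectors $\gamma,c\in\Gamma_P$, with the following properties.
\begin{enumerate}
\item $\gamma=\pi_P(\bar h_1,\dots,\bar h_m)+O(\epsilon^2+\ell)$. If $\gamma=0$ then $c=0$, and otherwise $|c\log(1/|\gamma|)-\gamma|\le|\gamma|/10$.
\item Near its $j$-th boundary circle, ${\mathcal J}$ is the graph of $d_j+w_j$. On that circle, $\|\partial_rw_j-c_j\|_{1,\alpha}\le C\epsilon^{5/4}$.
\item For every vector field $X$,
$$\Bigl|\delta{\mathcal J}(X)-\sum\delta D_j(X)\Bigr|\le C|\gamma|\Bigl\{\Bigl(|\gamma|+\ell+\sum\|\nabla d_j\|_{L^2}\Bigr)\sup|\nabla X|+\sup|\nabla^2X|\Bigr\}.$$
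\end{enumerate}
The quantities $\gamma$, $c$, $\partial_rw_j$ and $\delta{\mathcal J}$ depend continuously on the $h_j$.
\end{stmt}

\noindent Proof: For $x$ near $o$, let $n_j(x)\in T_xM$ be the vector pointing to the nearest point of $D_j$. Let $P_j(x)$ be the tangent plane there, transported to $x$. For $c'_j\perp P_j(x)$, let $g_j$ be the Jacobi field on $D_j$ which vanishes on the boundary and has at that point the singularity
$$g_j=c_j'\log r+R_j(x)c_j'+O(|c_j'|r).$$
For $c'\in\Gamma_{P(x)}$ with $\tau=|c'|$, the $j$-th end of $F_{P(x),c'}$ is the graph of
$$c_j'\log(r/\tau)+a_j(x,c')+O(\tau^2/r),$$
where $a_j$ is homogeneous of degree one in $c'$. The two expansions match when
\begin{equation}\label{E:match}
n_j(x)=c_j'\log(1/\tau)+a_j(x,c')-R_j(x)c_j'.
\end{equation}

Take $x$ and $\xi=c'\log(1/\tau)$ as unknowns. The map $(x,\xi)\mapsto n(x)-\xi$ has a uniformly invertible derivative, because $\bigcap P_j=0$. The remaining terms in (\ref{E:match}) have Lipschitz constant $O(1/|\log\epsilon|)$. So there is a unique solution of size $O(\epsilon)$, and it is continuous in the $h_j$. Put $\gamma=\pi_Pn(x)$ and $c=\pi_Pc'$. Since $d_j$ is within $O(\epsilon^2+\ell)$ of the harmonic extension of $h_j$, assertion 1 follows. If $\tau=0$ we take ${\mathcal J}=\bigcup D_j$.

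Otherwise put $T=\log(1/\tau)$ and $r_1=\tau^{2/3}$. We form an approximate solution from $\exp_xF_{P(x),c'}$ where $r\le r_1$ and from the graphs of the $g_j$ over the $D_j$ where $r\ge2r_1$, interpolating in between. Graphs are taken along a transversal bundle which is normal for $r\le1/4$ and consists of the Fermi fibers near the boundary. Extend $r$ over the core of the model so that it is comparable to $\tau$ there, and use H\"older norms for the induced metric divided by $r^2$.

On the overlap the two graphs differ by $O(r_1^2+\tau^2/r_1)$. Away from it, $r^2H$ is $O(r^3)$ on the inner part and $O(\tau^2T^2+\tau^3/r^2)$ on the outer part. Thus $\|r^2H\|_{0,\alpha}\le C\tau^{4/3}$.

We claim that the linearized operator $J$ satisfies
\begin{equation}\label{E:local}
\|v\|_{2,\alpha}\le CT^2\|r^2Jv\|_{0,\alpha}
\end{equation}
for small $\tau$ and for $v$ vanishing on the boundary. If not, Schauder estimates give a sequence with $\tau\to0$, $\sup|v|=1$ and $r^2Jv=o(T^{-2})$. On the punctured disks, $v$ subconverges to bounded Jacobi fields with zero boundary values, and these vanish. On the rescaled models it subconverges to the normal part of a constant $b$, by Lemma 3.1.

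On the $j$-th neck put $t=\log r$. The mean $\bar v_j$ of $v$ over circles satisfies
$$\bar v_j''=O(\tau/r+r+\tau^{1/2})+o(T^{-2}).$$
So away from the two ends of the neck, $\bar v_j$ is affine up to $o(1)$. At $r=r_1$ its slope is $-b_j/T+o(1/T)$, where $b_j$ is the component of $b$ normal to the $j$-th limiting plane. Green's identity for $v$ and the normal part of $b$, on the region $r\le r_1$, gives $\sum b_j\cdot\bar v_j'=o(1/T)$. Hence every $b_j$ vanishes, and $b=0$. Bounded harmonic functions on a cylinder are constant, so $v\to0$ uniformly. This contradiction proves (\ref{E:local}).

The nonlinear terms are $O(\|v\|_{2,\alpha}^2/\tau)$. The contraction principle therefore gives a minimal surface ${\mathcal J}$, with a correction of norm at most $CT^2\tau^{4/3}\le\tau^{5/4}$. Near the boundary $g_j=c_j\log|z|+O(\epsilon\tau)$, which gives assertion 2.

For assertion 3, remove from ${\mathcal J}$ a core of area $O(\tau^2)$. What remains consists of graphs of functions $d_j+w_j$ over regions $r\ge C\tau$, with $|\nabla w_j|\le C\tau/r$. Let $\Phi(z,d,\nabla d)$ be the integrand of $\delta D_j(X)$ in Fermi coordinates. When $d_j$ is replaced by $d_j+w_j$, it changes by $\Phi_{\nabla d}(0,0,0)\cdot\nabla w_j$, up to an error bounded by a constant times
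$$(|\nabla d_j|+|\nabla w_j|)|\nabla w_j|\sup|\nabla X|+(|w_j|+|\nabla w_j|)\sup(\ell|\nabla X|+|\nabla^2X|).$$
Since $w_j=0$ on the outer circle, the main term integrates to $O(\tau^2T\sup|\nabla X|)$. As $\tau T$ is comparable to $|\gamma|$, assertion 3 follows. Continuity follows from the contraction principle when $\tau\ne0$, and from these estimates when $\tau=0$. This proves the lemma.

\section{A random arrangement}\label{S:random}

\subsection{The construction}

Let $f$ and $\Omega$ be given. Choose a smooth compact domain $D\subset\Sigma$ which contains $\overline\Omega$ in its interior and on which the Jacobi operator with Dirichlet conditions is invertible. This is possible because the eigenvalues decrease strictly as the domain grows.

The normal bundle of $f$ has a nowhere vanishing section, by hypothesis if $n=3$ and because $\Sigma$ has the homotopy type of a graph if $n\ge4$. Thicken a neighborhood of $D$ along this section, take the smoothed boundary, and join its components by tubes outside $D$. We obtain a closed connected immersed surface $S_0$ extending $f|D$, which is orientable if $\Sigma$ is. Otherwise we choose local orientations arbitrarily.

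The small parameter is $\ell$. We put $L=\log(1/\ell)$, $\delta=1/(100n^2)$, and
$$s_0=A\sqrt L\,\ell,\qquad s_1=L^2s_0,\qquad s=\ell^{1-\delta},\qquad\rho_0=\ell^{-n\delta}s,\qquad\rho=\ell^{-\delta}\rho_0,$$
where $A$ is a large constant. Constants $C$ and $c$ are independent of $\ell$. We write $a\lesssim b$, or $a=\tilde O(b)$, if $|a|\le L^Cb$. Centers and radii of balls are understood to be rounded at the scale $\ell^2$, so that the number of balls is bounded by a power of $1/\ell$.

Let $N=\lceil\ell^{-\beta}\rceil$, with $\beta=\beta(n)$ large. Draw $\theta_1,\dots,\theta_N$ independently from $d\theta$, and put $S_a=S_{\theta_a}$. These are the {\em ordinary sheets\/}; $S_0$ is also called a sheet.

Fix a finite subset of $E$ whose image in each $S_\theta$ is $3\ell$-separated and $C\ell$-dense. Its images in the ordinary sheets are called {\em sites}. The sites of $S_0$ form a maximal $3\ell$-separated set of points at distance at least $3\ell$ from $D$. The {\em disk\/} and the {\em circle\/} of a site are those of intrinsic radius $\ell$ about it.

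Divide $M$ into {\em cells\/} of diameter at most $\ell^2$ and volume at least $c\ell^{2n}$. Independently in each cell, arrange the sites uniformly at random into ordered $m$-tuples, leaving fewer than $m$ over. A tuple $e$ is a {\em junction\/} if its tangent planes, transported to a point of the cell, are admissible. Its sites are then {\em partners}. We write $\Gamma_e$ and $\pi_e$ for the corresponding space and projection. For a normal field $u$ on the sheets, put
$$\gamma_eu=\pi_e(\bar u(y_1),\dots,\bar u(y_m)),\qquad e=(y_1,\dots,y_m),$$
where $\bar u(y)$ is the mean of $u$ over the circle of $y$. If $\xi$ is a normal vector at a site $y$ of $e$, we let $\pi_y\xi$ be the image under $\pi_e$ of the tuple whose only nonzero entry is $\xi$. If $y$ lies in no junction, $\pi_y=0$. For a vector field $X$ on $M$, Taylor's formula gives
\begin{equation}\label{E:ambient}
|\gamma_e(X^\perp)|\le C\ell^2\sup(|X|+|\nabla X|+|\nabla^2X|),
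\end{equation}
the supremum being taken within $2\ell$ of the cell.

\begin{stmt}{Lemma 4.1}
With probability tending to one as $\ell\to0$, the following hold.
\begin{enumerate}
\item For every Lipschitz function $\phi$ on $\Theta$, $|N^{-1}\sum\phi(\theta_a)-\int\phi\,d\theta|\le\ell^{20n}\|\phi\|_{\rm Lip}$. The number of sites in each cell is comparable to $N\ell^{2n-2}$, and their planes are asymptotically distributed with a density bounded above and below.
\item Given distinct cells $q,q'$ at distance $d\le c$, at most $CN\ell^{3n-2}$ ordinary sheets have sites in both. If $d\ge C\ell$ and $\xi$ is a unit vector orthogonal to the segment between the cells, the sum of $|\xi^\perp|^2$ over these sheets is at least $cN\ell^{4n-4}d^{2-n}$.
\item In each intrinsic disk of radius $s_0$ on a sheet, centered outside $D$, one has $\sum_y|\pi_y\xi|^2\ge cL|\xi|^2$ for all radially parallel normal fields $\xi$.
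\item Let $B$ be a small ball with normal coordinates. Assign a constant vector $v_a$ to each ordinary sheet having a site in a cell that meets $B$. Then there are vectors $U_q$, one for each such cell, such that
$$\sum_q\sum_{y\in q}|(v_{a(y)}-U_q)^\perp|^2\le C\sum_e|\pi_e(v^\perp)|^2+CL\sum_a|v_a|^2 .$$
The sums run over the ordinary sites in these cells and the junctions among them, and $a(y)$ is the sheet of $y$.
\item If $B$ has radius $10s_1$ and ${\mathcal S}$ is a set of at most $\ell^{1/20}N\ell^{n-2}$ sheets, then at most $C|{\mathcal S}|$ junctions in $B$ have two sites on sheets of ${\mathcal S}$.
\end{enumerate}
\end{stmt}

\noindent Proof: Divide $\Theta$ into pieces of diameter $\ell^{21n}$, and the planes over each cell into pieces of diameter $\ell$. By Hoeffding's inequality, all the frequencies occurring in 1 and 2 are within $N^{-1/3}$ of their means. These assertions therefore follow from Lemma 2.1 when $\beta$ is large. For the lower bound in 2, note that $E$ has at least $c\ell^{-4}d^2$ pairs of sites at the separation required by part 4 of that lemma. We now fix the sheets.

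We use the matrix Chernoff inequality \cite{Tr} in the following form. If $Z$ is a sum of independent positive semidefinite $k\times k$ matrices of norm at most $C$, and $t>0$, then $Z\ge\frac12{\bf E}Z-tI$ except with probability at most $ke^{-ct}$.

The sites in 3 number at least $cA^2L$ and lie in distinct cells, so the $\pi_y$ are independent. By 1 and the invariance of admissibility, ${\bf E}|\pi_y\xi|^2\ge c|\xi|^2$. Thus 3 follows when $A$ is large.

For 4, each cell contributes an independent summand of bounded norm, since an ordinary sheet has at most one site in a cell. It therefore suffices to prove that for normal vectors $v(y)$ at the ordinary sites of a single cell,
\begin{equation}\label{E:cell}
{\bf E}\sum_e|\pi_ev|^2\ge c\min_U\sum_y|v(y)-U^\perp|^2 .
\end{equation}
Suppose this fails along a sequence $\ell\to0$. We may assume that $v$ has mean square one and mean zero in $\R^n$. Then the mean of $\chi|\pi v|^2$ over all $m$-tuples of sites tends to zero, with $\chi$ as in the proof of Lemma 3.2. As there, it splits into a uniformly positive diagonal part and a part with continuous kernel. A weak limit of $v$ is an $L^2$ section which, by lower semicontinuity, satisfies the hypothesis of Lemma 3.2. It has mean zero, so it vanishes. The part with continuous kernel then tends to zero while the diagonal part does not. This contradiction proves (\ref{E:cell}).

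For 5, let $k=|{\mathcal S}|$. Each sheet has $\tilde O(1)$ sites near $B$. Call a cell meeting $B$ {\em heavy\/} if a fraction at least $\ell^{1/60}$ of its sites belong to ${\mathcal S}$. There are $\tilde O(k\ell^{-1/60}/(N\ell^{2n-2}))$ heavy cells. By 2, the number of ordinary sheets with sites in two of them is
$$\tilde O\bigl(k^2\ell^{-1/30}/(N\ell^{n-2})\bigr)=\tilde O(\ell^{1/60}k).$$
So at most $2k$ sites of ${\mathcal S}$ lie in heavy cells. The sheet $S_0$ is harmless here, because $k$ exceeds a power of $1/\ell$ if any cell is heavy.

Now take $j$ given sites of ${\mathcal S}$ in the other cells, and expose their tuples one at a time. The probability that they lie in distinct tuples, each containing a second site of ${\mathcal S}$, is at most $(C\ell^{1/60})^j$. For $j\ge k$ there are at most $L^{Cj}$ choices of these sites, and there are at most $(N+1)^k$ choices of ${\mathcal S}$. Taking $j$ to be a large multiple of $k$ and summing over $k$ and $B$ proves 5.

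\vskip .1in
We fix an arrangement with these properties. Two kinds of error will be called {\em negligible\/}: those from replacing an average over sheets by an integral over $\Theta$, and contributions of $S_0$ or its junctions to sums divided by $N$. The quantities to which this applies have size and Lipschitz constant at most $\ell^{-10n}$, so these errors are $O(\ell^{10n})$.

\subsection{The sheets move together}

Let $\mu$ be $N^{-1}$ times the area measure of the ordinary sheets. For a ball $B$ of radius $\sigma$, put
$$|u|_B^2=\sigma^{-n}\int_B|u|^2d\mu,\qquad
e(u,B)^2=\sigma^{-n}\Bigl(\int_B(|u|^2+|\nabla u|^2)d\mu+\frac1N\sum_{e}|\gamma_eu|^2\Bigr),$$
where the sum runs over the junctions of ordinary sheets in $B$. Let $\cM(u)$ and $\cE(u)$ be the suprema of $|u|_B$ and $e(u,B)$ over balls of radius $\rho$. A {\em homothetic field\/} on $B$ is a field $b+\lambda x$ in normal coordinates, with $b\in\R^n$ and $\lambda\in\R$.

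\begin{stmt}{Lemma 4.2}
If $B$ has radius $\sigma=s$ or $\sigma=\rho_0$, there is a homothetic field $U$ with $|u-U^\perp|_B\lesssim\sigma\,e(u,CB)$.
\end{stmt}

\noindent Proof: For $s\le\sigma\le\rho$, we first obtain the weaker bound $|u-U^\perp|_B\lesssim\eta$, where
$$\eta=\sigma\,e(u,5B)+(\ell/\sigma)|u|_{5B}.$$
For each ordinary sheet meeting $3B$, let $v_a\in\R^n$ be the mean of $u$ over $S_a\cap5B$. By the Poincar\'e and trace inequalities, $u-v_a^\perp$ and $\bar u(y)-v_a^\perp$ have mean square $\tilde O(\eta^2)$, over these sheets and over their sites in $3B$ respectively. Part 4 of Lemma 4.1, applied to $2B$, gives a field $U'$, constant on cells, for which $(v_a-U')^\perp$ has mean square $\tilde O(\eta^2)$ over sites. By part 1, $U'$ has mean square $\tilde O(\eta^2+|u|_{5B}^2)$.

Now compare two sites of the same sheet, and sum over all such pairs using part 2. The tangent plane of a sheet turns by $O(\sigma)$ in $5B$. We find that
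$$\sigma^{-1}(U'(x)-U'(x'))\wedge(x-x')$$
has mean square $\tilde O(\eta^2)$ on $2B\times2B$. The pairs with $|x-x'|\le C\ell$ are covered by the bound on $U'$.

On a Euclidean ball, the operator $U\mapsto(U(x)-U(x'))\wedge(x-x')$ has closed range in $L^2$. Indeed, contracting with $x-x'$ and integrating in $x'$ gives multiplication by a positive definite matrix plus an operator of finite rank. Its kernel consists of smooth fields whose derivative is scalar, that is, of homothetic fields. Hence $U'$ is within $\tilde O(\eta)$, in mean square, of a homothetic field $U$. Along each sheet $U^\perp$ is constant up to $O(\sigma\sup|U|)$, and a sheet meeting $B$ has at least $c(\sigma/\ell)^2$ sites in $2B$. The weaker bound follows.

For homothetic $U$ we have $e(U^\perp,5B)\lesssim|U^\perp|_{5B}$, by (\ref{E:ambient}). We may therefore subtract the best homothetic approximation on $5B$ before applying the weaker bound. This gives
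$$\min_U|u-U^\perp|_B\lesssim\sigma\,e(u,5B)+\ell^\delta\min_U|u-U^\perp|_{5B}.$$
After $1/\delta$ iterations the last term is absorbed by the first, and the lemma is proven.

\vskip .1in
Combining the fields for $\sigma=s$ by a partition of unity, we obtain a smooth field $U_u$ on $M$ such that
\begin{equation}\label{E:Uu}
\cM(u-U_u^\perp)\lesssim s\,\cE(u).
\end{equation}
Call $Y$ a {\em bump\/} if it is supported in a ball of radius $\rho_0$ and $|\nabla^jY|\le\rho_0^{-n-j}$ for $j\le4$. A homothetic field on such a ball is controlled by its pairings with bumps. So the case $\sigma=\rho_0$, averaged over a ball of radius $\rho$, gives
\begin{equation}\label{E:M}
\cM(u)\lesssim\rho_0\,\cE(u)+\sup_Y\Bigl|\int\la u,Y\ra d\mu\Bigr|.
\end{equation}

The {\em probe\/} of a bump $Y$ is the field $X=(\cL+\Pi)^{-1}WY$. If $d$ is the distance to the center of the bump, the usual estimates for Green's kernel give $|\nabla^jX|\le C(\rho_0+d)^{2-n-j}$ for $j\le3$. For a cover of $M$ by balls $B$ of radius $\rho$ with bounded overlap, it follows that
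\begin{equation}\label{E:probe}
\sum_B\rho^n\sup_B(|X|+|\nabla X|)\lesssim1,\qquad\sum_B\rho^n\sup_B|\nabla^2X|\lesssim(\rho/\rho_0)^n=\rho_0/s .
\end{equation}
Let $Z$ be either null family in (\ref{E:null}), formed from a probe. Its pairing with $U_u$ is negligible. By (\ref{E:Uu}) and (\ref{E:probe}),
\begin{equation}\label{E:pair}
\Bigl|\int\la u,Z\ra d\mu\Bigr|\lesssim\rho_0\,\cE(u).
\end{equation}

\section{The linear problem}\label{S:linear}

Put $\varrho=\ell$, except on $D$, where $\varrho=\ell+\hbox{dist}(\cdot,\partial D)$. We work with continuous normal fields that are $C^{2,\alpha}$ up to each side of the circles, with norm
$$\|u\|=\sup\bigl(|u|+\varrho|\nabla u|+\varrho^2|\nabla^2u|+\varrho^{2+\alpha}[\nabla^2u]_\alpha\bigr).$$
A {\em force\/} $g$ consists of a normal density $g_0$ on the sheets, piecewise of class $C^\alpha$, and a normal density $g_1$ on the circles. Its norm is
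$$\|g\|'=\sup\bigl(\varrho^2|g_0|+\varrho^{2+\alpha}[g_0]_\alpha\bigr)+\sup\bigl(\ell|g_1|+\ell^2|\nabla g_1|+\ell^{2+\alpha}[\nabla g_1]_\alpha\bigr).$$
We write $g[v]$ for $N^{-1}$ times the pairing of $g$ with $v$.

For example, $\nabla^*\nabla u$ is a force when taken in the sense of distributions. So is the adjoint $\gamma_e^*c$ for $c\in\Gamma_e$, and its norm is comparable to $|c|$. So is the first variation $\cF_0$ of the area of the sheets. Since $D$ is minimal, $\|\cF_0\|'\le C\ell^2$.

Let $I_\ell$ be a smoothing operator on vector fields, obtained from a partition of unity and convolution in charts with an even kernel of width $\ell$. Locally,
\begin{equation}\label{E:smooth}
|I_\ell X-X|+\ell|\nabla(I_\ell X-X)|\le C\ell^2\|X\|_{C^2}.
\end{equation}
Given a linear functional $\nu$ on vector fields, let $\nu^\sharp$ be the force with density $(W^{-1}I_\ell^*\nu)^\perp$ on the ordinary sheets and zero on $S_0$. Then $\nu^\sharp[X^\perp]=\nu(I_\ell X)$, up to a negligible error. We first apply this to
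$$b_v(X)=\int\la v,W^{-1}(\cL+\Pi-\cL_0)X\ra\,d\mu .$$
Since $\cL-\cL_0$ has order at most one, $\|b_v^\sharp\|'\le C\ell\|v\|$.

Suppose that we are given endomorphisms $k_e$ of the spaces $\Gamma_e$, not necessarily symmetric, with
\begin{equation}\label{E:k}
|k_e|\le C/L,\qquad\la k_e\xi,\xi\ra\ge c|\xi|^2/L .
\end{equation}
Let $V$ be the identity on the ordinary sheets, and on $S_0$ let it be the potential in the second variation of area. We define
$$\cA v=\nabla^*\nabla v+Vv+\sum_e\gamma_e^*k_e\gamma_ev+b_v^\sharp .$$
The last term is included so that $\cA$ acts like $\cL+\Pi$ on a large scale. Indeed, let $X$ be the probe of a bump $Y$, and suppose that $\|v\|\le\ell^{1.9}$. Apply (\ref{E:pair}) to the first two terms, (\ref{E:ambient}) and (\ref{E:probe}) to the third, and (\ref{E:smooth}) to the fourth. The result is
\begin{equation}\label{E:macro}
(\cA v)[X^\perp]=\int\la v,Y\ra d\mu+\tilde O(\rho_0\,\cE(v)+\ell^2).
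\end{equation}

\begin{stmt}{Proposition 5.1}
For small $\ell$, the operator $\cA$ is invertible. Suppose that
$$g=t\cF_0+\sum_e\gamma_e^*\beta_e+g',\qquad0\le t\le1,\quad|\beta_e|\lesssim\ell^2,\quad\|g'\|'\lesssim\ell^{2.1},$$
and that $|g[X^\perp]|\lesssim\rho s$ for every probe $X$. Then $v=\cA^{-1}g$ satisfies $\cE(v)\lesssim s$ and $\|v\|\le\ell^{1.92}$.
\end{stmt}

\noindent Proof: It suffices to prove the two estimates for solutions of $\cA v=g$ with $\|v\|\le\ell^{1.9}$. Indeed, the hypotheses on $g$ are preserved under multiplication by numbers in $[0,1]$, so scaling then excludes larger solutions. It also shows that the kernel is zero, and $\cA$ is Fredholm of index zero. We may absorb $b_v^\sharp$ into $g'$ whenever we use only the size of $g'$.

\vskip .05in\noindent
{\em Step 1: Mean square estimates.} By (\ref{E:M}) and (\ref{E:macro}),
\begin{equation}\label{E:step1}
\cM\lesssim\rho_0\cE+\rho s,\qquad\hbox{where }\cM=\cM(v),\ \cE=\cE(v).
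\end{equation}
Pair the equation on the ordinary sheets with $\chi^2v$, where $\chi$ is a cutoff on $M$ at scale $\rho$, and divide by $\rho^n$. We use the trace inequality on the circles throughout.

The derivatives of $\chi$ produce errors $\tilde O(\cE(\cM+\ell\cE)/\rho)$ on the left. On the right, $\cF_0[\chi^2U_v^\perp]$ is negligible by part 1 of Lemma 2.1, so $\cF_0$ contributes $\tilde O(s\cE)$ by (\ref{E:Uu}). The $\beta_e$ contribute $\tilde O(\ell\cE+\ell\cM/\rho)$, and $g'$ contributes $\tilde O(\ell^{0.1}(\cM+\ell\cE))$. Since $\ell^{0.1}\rho\le s$, we obtain $\cE\lesssim s+\cM/\rho$. Combining this with (\ref{E:step1}) and $\rho_0/\rho=\ell^\delta$ gives
\begin{equation}\label{E:L2}
\cE\lesssim s,\qquad\cM\lesssim\rho s .
\end{equation}

\vskip .05in\noindent
{\em Step 2: A single sheet.} For a site $y$, put
$$z(y)=\int(\ell^{-2}|v|^2+|\nabla v|^2),$$
the integral being taken over the intrinsic disk of radius $C\ell$ about $y$. Here $C$ is so large that the disks of half this radius cover the sheets outside $D$, together with the $\ell$-neighborhood of $\partial D$.

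On the sheet $S$ of $y$, let $r$ be the distance to $y$ and $h$ the distance to $D$. On an ordinary sheet we regard $D$ as empty and put $h=\infty$. For a small constant $\kappa$, set
$$\zeta=\zeta_y=(1+\kappa r/s_0)^{-3/4}\exp\bigl(-\kappa\min\{r,\,h+h(y)\}/s_0\bigr).$$
This is symmetric in the two points. Its slowly decaying part, outside $D$, is concentrated along the curve $\partial D$. Summing over the sites $y'$ of $S$, we find that
\begin{equation}\label{E:zeta}
\sum_{y'}\zeta_y(y')^2\le CL,\qquad\sum_{r(y')\ge s_1}\zeta_y(y')^2\le C,\qquad\int_S\zeta^2\varrho^{-2}\lesssim1 .
\end{equation}

Let $w=\zeta v$ and $R=\int_S|\nabla w|^2+L^{-1}\sum_{y'}|\pi_{y'}\bar w(y')|^2$. Part 3 of Lemma 4.1 and the Poincar\'e inequality on disks of radius $s_0$ give
\begin{equation}\label{E:pin}
s_0^{-2}\int_{S-D}|w|^2\le CR .
\end{equation}
We claim that
\begin{equation}\label{E:hardy}
\int_S|\nabla\log\zeta|^2|w|^2\le\frac{27}{32}\int_S|\nabla w|^2+C\kappa R+C\int_S|w|^2 .
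\end{equation}
Outside $D$ we have $|\nabla\log\zeta|\le2\kappa/s_0$, so (\ref{E:pin}) applies. The same bound and the Poincar\'e inequality handle the region $r\le s_0/\sqrt\kappa$. On $D$ we have $|\nabla\log\zeta|\le3/(4r)$. For $r$ less than a small constant, the circle of radius $r$ about $y$ meets $D$ within an arc of angle $1.1\pi$. On this circle Wirtinger's inequality gives
$$\int_{D}|w|^2\le\frac32r^2\int|\nabla w|^2+C\int_{S-D}|w|^2 .$$
Multiplying by $9/(16r^2)$ and integrating over $r\ge s_0/\sqrt\kappa$ proves (\ref{E:hardy}), whose last term covers the larger values of $r$.

Now pair the equation on $S$ with $\zeta^2v$. We have
$$\la\nabla v,\nabla(\zeta^2v)\ra=|\nabla w|^2-|\nabla\log\zeta|^2|w|^2 .$$
By (\ref{E:k}), a site $y'$ contributes at least
$$\frac cL|\pi_{y'}\bar w(y')|^2-\frac CL\zeta(y')^2\sum_{y''}z(y''),$$
where $y''$ runs over its partners. This is up to errors due to the variation of $\zeta$ on the circles, whose sum is $o(R)$ by (\ref{E:pin}). The right side of the equation has norm $\tilde O(\ell^2)$, so it contributes $\tilde O(\ell^{3.9})$ by (\ref{E:zeta}). Also $\int|w|^2\lesssim s_0^{3/2}\ell^{3.8}$. For small $\kappa$, these estimates and (\ref{E:hardy}) bound $R$. Comparison of means over concentric disks gives $z(y)\le C\log(s_0/\ell)\,R$. Thus
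\begin{equation}\label{E:rec}
z(y)\le C\,\frac{\log L}{L}\sum_{y'}\zeta_y(y')^2\sum_{y''}z(y'')+\tilde O(\ell^{3.9}).
\end{equation}

\vskip .05in\noindent
{\em Step 3: From mean to maximum.} The coefficients in (\ref{E:rec}) are small, but their sum is not. A large value of $z$ therefore requires many large values among the partners, and part 5 of Lemma 4.1 will rule this out.

Group the sites of each sheet into {\em tiles}, according to the nearest point of a maximal $s_1$-separated set. In each tile $p$, choose a site $y_p$ at which $z$ takes its maximum value $z_p$. Call $p$ {\em high\/} if $z_p>\ell^{3.9}$. By (\ref{E:L2}), the number of high tiles meeting a ball of radius $10s_1$ is
$$\tilde O\bigl(N\rho^n\ell^{-2}(\rho s)^2\ell^{-3.9}\bigr)=\tilde O(\ell^{0.07}N\ell^{n-2}),$$
since $(n^2+4n+6)\delta\le0.03$.

Form a multigraph on the high tiles. It has one edge from $p$ to $p'$ for each site $y'$ within intrinsic distance $s_1$ of $y_p$ and each partner $y''\in p'$ of $y'$. Cover $M$ by balls of radius $10s_1$ with bounded overlap, such that the balls of half the radius still cover, and apply part 5 of Lemma 4.1 in each. We see that any $k$ high tiles span at most $Ck$ edges. By repeatedly removing a vertex of least degree, we can therefore assign each edge to one of its ends so that each tile receives at most $C$ edges.

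On the high tiles, (\ref{E:rec}) now reads
$$z\le(K_1+K_2+K_3)z+\tilde O(\ell^{3.9}),$$
where the $K_i$ are nonnegative matrices. The matrix $K_1$ comes from the edges assigned to their initial tile, $K_2$ from the other edges, and $K_3$ from the sites $y'$ farther than $s_1$ from $y_p$. By (\ref{E:zeta}):
\begin{itemize}
\item $K_1$ and $K_3$ have row sums at most $C(\log L)/L$ and column sums at most $L^C$;
\item $K_2$ has row sums at most $C\log L$ and column sums at most $C(\log L)/L$.
\end{itemize}
A nonnegative matrix with row sums at most $a$ and column sums at most $b$ has norm at most $a^{1-1/q}b^{1/q}$ on $l^q$. So for each large fixed $q$, all three norms tend to zero with $\ell$. There are at most $N\ell^{-2}$ tiles, and hence
$$\max z\lesssim(N\ell^{-2})^{1/q}\ell^{3.9}\le\ell^{3.88}$$
when $q$ is large.

Local Schauder estimates, after subtracting a function with the prescribed jumps across the circles, now bound the norm of $v$ by $\tilde O(\ell^{1.94})$ outside $D$ and near $\partial D$.

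On $D$, the field $v$ solves the Jacobi equation with right side $\tilde O(\ell^2\varrho^{-2})$. The Dirichlet Green's function of the scalar Laplacian integrates $\varrho^{-2}$ to $O(L)$. By Kato's inequality, the solution of the same boundary problem without the potential $V$ is $\tilde O(\ell^{1.94})$. Invertibility of the Jacobi operator on $D$ gives the same bound for $v$. Interior estimates at scale $\varrho$ yield $\|v\|\lesssim\ell^{1.94}$, and Proposition 5.1 is proven.

\section{Proof of the Main Theorem}\label{S:proof}

Let ${\mathcal C}$ be the set of normal fields with $\|u\|\le\ell^{1.9}$ and $\cE(u)\le\ell^{-\delta}s$. It is convex, and compact in the piecewise $C^{2,\alpha/2}$ topology. Given $u\in{\mathcal C}$, apply Lemma 3.3 at each junction $e$ to the values of $u$ on its circles, with $\epsilon=C\ell^{0.9}$. Returning to the original units, we obtain a surface ${\mathcal J}_e$, disks $D_{e,j}$, and vectors $\hat\gamma_e,c_e\in\Gamma_e$, with
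$$\hat\gamma_e=\gamma_eu+O(\ell^2).$$

\subsection{The equation}

For a graph over one side of a circle, let $p$ be the derivative of the area integrand with respect to the radial derivative. With the boundary values fixed, $p$ is a function of the radial derivative whose differential is the identity up to $O(\epsilon)$.

Let $\cF(u)$ be the following force. On the sheets it is the Euler--Lagrange expression for the area of the graphs $S_a^u$. On a circle of a junction it is
\begin{equation}\label{E:jump}
p(u_{\rm in})-p(u_{\rm out})+p(d_j+w_j)-p(d_j).
\end{equation}
On the other circles it consists of the first two of these terms.

Suppose that $\cF(u)=0$. Then the graphs are minimal away from the circles, so $u=d_j$ on the disks of the junctions. By (\ref{E:jump}), the surfaces ${\mathcal J}_e$ meet the graphs outside these disks to first order. Replacing the disks by the ${\mathcal J}_e$ therefore gives a closed immersed minimal surface, which is smooth by elliptic regularity. Its component containing $S_0$ minus the disks includes the graph of $u$ over $D$. Since $\|u\|\le\ell^{1.9}$, this graph converges smoothly to $f$ on $\Omega$ as $\ell\to0$. The gluing respects orientations. So the Main Theorem will follow once we find a zero of $\cF$ in ${\mathcal C}$.

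\subsection{The first variation}

To control $\cF$ on a large scale, we compare it with the true first variation
$$G_u(X)=\frac1N\Bigl(\sum_a\delta S_a^u(X)+\sum_e\Bigl(\delta{\mathcal J}_e(X)-\sum_j\delta D_{e,j}(X)\Bigr)\Bigr),$$
which vanishes on Killing fields.

\begin{stmt}{Lemma 6.1}
For $u\in{\mathcal C}$ and any probe $X$,
\begin{equation}\label{E:G}
G_u(X)=\int\la u,W^{-1}\cL X\ra\,d\mu+\tilde O(\rho s).
\end{equation}
For any vector field $X$, the difference $\nu_u(X)=G_u(X)-\cF(u)[X^\perp]$ satisfies
\begin{equation}\label{E:nu}
|\nu_u(X)|\lesssim\epsilon\,\ell^{-2}\|\cF(u)\|'\int_M\sup_{B_{C\ell}(x)}(|X|+\ell|\nabla X|)\,dx .
\end{equation}
\end{stmt}

\noindent Proof: Expand $\delta S_a^u(X)$ in $u$. The average of the terms of order zero is negligible, by part 1 of Lemma 2.1. The linear terms give the main term in (\ref{E:G}), by (\ref{E:pair}), with error $\tilde O(\rho_0\cE(u))=\tilde O(\rho s)$. The remainder is bounded pointwise by a constant times
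$$(|u|+|\nabla u|)^2(|X|+|\nabla X|)+|u|(|u|+|\nabla u|)|\nabla^2X|+|u|^2|\nabla^3X| .$$
By (\ref{E:probe}), it contributes $\tilde O(\cE(u)^2+\ell^2)$.

On the disks of a junction, $\|\nabla d_j\|_{L^2}\le C(\|\nabla u\|_{L^2}+\ell^2)$, as one sees by testing the equation for $d_j$ with $d_j-u$. So by part 3 of Lemma 3.3, the term of $G_u(X)$ belonging to $e$ is at most
$$\frac CN|\hat\gamma_e|\Bigl\{\bigl(|\hat\gamma_e|+\ell^2+\|\nabla u\|_{L^2}\bigr)\sup|\nabla X|+\ell^2\sup|\nabla^2X|\Bigr\}.$$
By (\ref{E:probe}), these terms sum to $\tilde O((\cE(u)+\ell)^2+\rho_0(\cE(u)+\ell))=\tilde O(\rho s)$. This proves (\ref{E:G}).

For (\ref{E:nu}), integrate by parts. Then $G_u(X)$ becomes the pairing of $X$ with the mean curvature of the graphs and with a signed sum of conormals on each circle. Away from the circles, this is the pairing of $\cF(u)$ with the projection of $X$ to the Fermi fibers along the graph. That projection differs from $X^\perp$ by $O(\epsilon(|X|+\ell|\nabla X|))$.

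On a circle, the component of the sum of conormals along the fibers is (\ref{E:jump}). The other components are the same combination with $p$ replaced by a function of Lipschitz constant $O(\epsilon)$. They are therefore bounded by
$$C\epsilon\bigl(|\nabla(u_{\rm in}-d_j)|+|\nabla(u_{\rm out}-d_j-w_j)|\bigr).$$
The first difference is $O(\|\cF(u)\|'/\ell)$ by Schauder estimates on the disk, and then so is the second, by (\ref{E:jump}). Circles that belong to no junction are treated in the same way. This proves the lemma.

\vskip .1in
Define a Killing field $Z_u$ and a functional $\omega_u$ by
$$\omega_u(X)=\int\la u,W^{-1}\Pi X\ra\,d\mu=\int_M\la Z_u,X\ra,$$
and set
$$\tilde\cF(u)=\cF(u)+\nu_u^\sharp+\omega_u^\sharp .$$
By (\ref{E:nu}), $\|\nu_u^\sharp\|'\lesssim\epsilon\|\cF(u)\|'$.

\begin{stmt}{Lemma 6.2}
If $\tilde\cF(u)=0$, then $\cF(u)=0$.
\end{stmt}

\noindent Proof: Let $Z=Z_u$, and let $|Z|$ be its $L^2$ norm. Absorbing $\nu_u^\sharp$, we find that $\|\cF(u)\|'\lesssim\ell^2|Z|$. Since $G_u(Z)=0$,
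$$0=\tilde\cF(u)[Z^\perp]=-\nu_u(Z)+\nu_u^\sharp[Z^\perp]+\omega_u^\sharp[Z^\perp].$$
The first two terms are $\tilde O(\epsilon|Z|^2)$ by (\ref{E:nu}), and the last is $(1+o(1))|Z|^2$. Hence $Z=0$, and the lemma follows.

\subsection{The fixed point}

We now choose the $k_e$ in terms of $u$. If $|\hat\gamma_e|\ge2\ell^2$, put $t_e=\log(\ell/|\hat\gamma_e|)$ and
$$k_e\xi=2\pi\Bigl(\frac{\xi}{t_e}+\Bigl(c_e-\frac{\hat\gamma_e}{t_e}\Bigr)\frac{\la\hat\gamma_e,\xi\ra}{|\hat\gamma_e|^2}\Bigr).$$
If $|\hat\gamma_e|\le\ell^2$, put $k_e=1/L$. In between, interpolate linearly between the two formulas. Wherever $t_e$ is used, $0.8L\le t_e\le L$. So part 1 of Lemma 3.3 gives (\ref{E:k}), and also
\begin{equation}\label{E:hooke}
2\pi c_e=k_e\gamma_eu+O(\ell^2).
\end{equation}
Let $\cA_u$ be the resulting operator, and put $g_u=\cA_uu-\tilde\cF(u)$. We check that $-g_u$ satisfies the hypotheses of Proposition 5.1.

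The first variation of the area of the graphs is $\cF_0+\nabla^*\nabla u+Vu$ plus a force of norm $O(\|u\|^2/\ell+\ell^2\|u\|)=O(\ell^{2.8})$. Here we use that $V$ is the exact potential on $S_0$. By part 2 of Lemma 3.3, the last two terms of (\ref{E:jump}) give $\sum\gamma_e^*(2\pi c_e)$ plus a force of norm $O(\ell\epsilon^{5/4})=O(\ell^{2.125})$. The forces $b_u^\sharp$, $\nu_u^\sharp$ and $\omega_u^\sharp$ have norm $\tilde O(\ell^{2.8})$. In view of (\ref{E:hooke}), $-g_u$ has the required form with $t=1$.

Next, let $X$ be the probe of a bump $Y$. By (\ref{E:smooth}) and Lemma 6.1,
$$\tilde\cF(u)[X^\perp]=G_u(X)+\omega_u(X)+\tilde O(\ell^2)=\int\la u,Y\ra\,d\mu+\tilde O(\rho s).$$
By (\ref{E:macro}), the same expansion holds for $(\cA_uu)[X^\perp]$. Thus $|g_u[X^\perp]|\lesssim\rho s$.

Proposition 5.1 now shows that $u\mapsto\cA_u^{-1}g_u$ maps ${\mathcal C}$ into itself when $\ell$ is small. This map is continuous in the piecewise $C^{2,\alpha/2}$ topology, since the construction in Lemma 3.3 applies equally with exponent $\alpha/2$. By Schauder's theorem it has a fixed point $u$. Then $\tilde\cF(u)=0$, so $\cF(u)=0$ by Lemma 6.2. This finishes the proof of the Main Theorem.

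\subsection{The corollaries}

Let $P\subset T_xM$ be a two-plane. By the implicit function theorem, the image under $\exp_x$ of a small circle in $P$ bounds a minimal disk whose tangent planes are close to $P$. Applying the Main Theorem to this disk gives the density asserted in Corollary 1. Finitely many closed surfaces cannot have dense union, so there are infinitely many distinct images.

For Corollary 2, each approximating immersion $f_i$ covers a prime minimal surface. When $n\ge5$ and the metric is generic, that surface is embedded, by the Main Theorem of \cite{Mo} and its nonorientable version; see also \cite{Wh}. Since $f$ is an embedding, so is $f_i\circ\iota_i$ for large $i$, provided we start from a slightly larger $\Omega$. Hence $\iota_i$ descends to an embedding of $\Omega$ into the prime surface, and Corollary 2 follows.

\end{document}
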